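\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SL}{\operatorname{SL}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt,topsep=4pt}

\begin{document}

\title{On the dimension of compact projective Coxeter polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $d\ge4\cdot10^9$ the open simplex is the only properly convex domain on which a discrete group generated by projective reflections acts cocompactly. Thus Vinberg's theorem on the absence of compact hyperbolic Coxeter polytopes in large dimension extends to convex projective geometry, with no assumption of strict convexity. It follows that in these dimensions a group dividing any other domain is not virtually a Coxeter group.
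\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sph^d$ be the sphere of rays in $\RR^{d+1}$. A convex open set $\Omega\subset\Sph^d$ is \emph{properly convex} if its closure lies in an open hemisphere, and a discrete group $\Gamma<\SL^{\pm}_{d+1}(\RR)$ \emph{divides} $\Omega$ if it preserves $\Omega$ and $\Omega/\Gamma$ is compact. A \emph{reflection} is a linear involution whose fixed space is a hyperplane. When $\Gamma$ is generated by reflections and divides $\Omega$, the mirrors cut $\Omega$ into copies of a compact convex polytope $P$~\cite{Vin71}. We call $P$ a \emph{compact projective Coxeter polytope}. (In the terminology of~\cite{Mar17}, these are the perfect loxodromic Coxeter polytopes.) If $\Omega$ is an ellipsoid, then $P$ is a compact Coxeter polytope in $\HH^d$.

Reflection groups have supplied many of the basic examples of divisible domains. In dimension two they gave the first nonhomogeneous ones~\cite{KV67}. Benoist~\cite{Ben06} used them to build the first indecomposable nonhomogeneous examples that are not strictly convex, and Choi, Lee and Marquis~\cite{CLM20} obtained further ones by Dehn filling in dimensions four to six. In every dimension $d\ge2$, the affine Coxeter group $\widetilde A_d$ divides an open simplex~\cite{MV00,Mar17}. Apart from this family, the known examples all have small dimension, although indecomposable nonhomogeneous divisible domains that are not strictly convex exist in every dimension $d\ge3$~\cite{BV24}.

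For ellipsoids this scarcity is explained by Vinberg's theorem~\cite{Vin84} that $\HH^d$ contains no compact Coxeter polytope for $d\ge30$. Prokhorov and Khovanskii~\cite{Pro86,Kho86} proved the bound $d\le995$ for finite volume, recently lowered to $81$ in~\cite{GZ26b} and to $57$ in~\cite{Kol26}. Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS03} showed that a Gromov hyperbolic Coxeter group which is a virtual Poincar\'e duality group has dimension at most $61$. Since a group dividing $\Omega$ is Gromov hyperbolic exactly when $\Omega$ is strictly convex~\cite{Ben04}, this settles the strictly convex case of the following problem.
\begin{quote}
\emph{Do reflection groups divide properly convex domains other than simplices in arbitrarily large dimension?}
\end{quote}

\noindent We know of no earlier bound in the general case. The answer is negative.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a group generated by reflections which divides a properly convex domain $\Omega\subset\Sph^d$. If $d\ge4\cdot10^9$, then the fundamental polytope $P$ is a simplex, $\Gamma$ is the affine Coxeter group $\widetilde A_d$, and $\Omega$ is an open simplex.
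\end{theorem}

We have not tried to optimize the constant, and in the special cases above the earlier bounds are far smaller. The hypothesis on $\Gamma$ can be made purely algebraic.

\begin{corollary}\label{cor:abstract}
Let $\Gamma$ divide a properly convex domain $\Omega\subset\Sph^d$ with $d\ge4\cdot10^9$. If $\Omega$ is not a simplex, then no subgroup of finite index in $\Gamma$ is isomorphic to a Coxeter group.
\end{corollary}

\subsection*{Outline of the proof}
Vinberg's argument shows that triangular and quadrilateral $2$-faces are too rare to satisfy Nikulin's inequality~\cite{Nik81}. It uses the Lorentzian form, and the fact that the minimal nonspherical subdiagrams have at most five nodes. Neither is available here. In general $\Gamma$ preserves no quadratic form, and its diagram may contain cycles $\widetilde A_n$. Such a cycle can give an $n$-dimensional simplex as a face of $P$, and with it a great many triangles.

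We therefore count facets instead of polygons, following an idea of Guo and Zheng~\cite{GZ26a}. They bound the number of facets of a right-angled $4$-polytope from below by sorting the nearby vertices of the dual sphere according to the places where they attach to a fixed link. The count works because attachments at two places are forced to occur, while a single vertex can account for only a few of them. We make such a count around a vertex $V$ of a $k$-face $F$ of $P$, reading the attachments from the Coxeter diagram of $V$.

Suppose that $F$ is not a simplex. We show that among any $1200$ well-separated facets of $F$ through $V$, there are two near which a common facet attaches (Proposition~\ref{prop:two}). If not, a form of Sperner's lemma produces a vertex made of facets that attach at one place each, and this forces the Cartan matrix to have rank greater than $d+1$. Each facet accounts for at most fifteen pairs, so for large $k$ the face $F$ has at least
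\[
 \frac{k^2}{5\cdot10^6}
\]
facets that are not simplices (Proposition~\ref{prop:count}). By induction, the number of vertices of $F$ grows like $k!$ up to an exponential factor. On the other hand, every simple polytope of dimension $d\ge16k$, other than a simplex, has a $k$-face which is not a simplex and has at most $2k\cdot16^k$ vertices (Proposition~\ref{prop:small}). For large $k$ the two estimates are incompatible.

\subsection*{Organization}
Section~\ref{sec:prelim} recalls what we need about Cartan matrices and Coxeter diagrams. Section~\ref{sec:two} finds facets attached at two places, and Section~\ref{sec:count} counts them. Section~\ref{sec:small} concerns arbitrary simple polytopes. Theorem~\ref{thm:main} and Corollary~\ref{cor:abstract} are proved in Section~\ref{sec:proof}, which closes with two questions. No computer calculation is used.

\section{Preliminaries}\label{sec:prelim}

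\subsection{Projective Coxeter polytopes}
Let $P\subset\Sph^d$ be a compact projective Coxeter polytope with group $\Gamma$, and let $S$ be its set of facets. Then $P=\{\alpha_s\le0\text{ for all }s\in S\}$, and the reflection in $s$ is $x\mapsto x-\alpha_s(x)b_s$ for a linear form $\alpha_s$ and a vector $b_s$. The \emph{Cartan matrix} $A=(\alpha_s(b_t))_{s,t\in S}$ has rank at most $d+1$. Rescaling the pairs $(\alpha_s,b_s)$ conjugates $A$ by a positive diagonal matrix. We use the following results of Vinberg~\cite{Vin71}; see also~\cite[Section~2]{Mar17}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item The reflections in the facets are Coxeter generators of $\Gamma$. We have $A_{ss}=2$. For $s\ne t$ the entries $A_{st}$ and $A_{ts}$ are both zero or both negative. Their product is $4\cos^2(\pi/m_{st})$ if the Coxeter label $m_{st}$ is finite, and is at least $4$ otherwise.
\item $P$ is simple. A set $T\subset S$ of facets has a common point if and only if it is \emph{spherical}, that is, generates a finite group.
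\item The Coxeter diagram is connected, and no vector $c$ with positive entries satisfies $Ac=0$.
\end{enumerate}
We identify facets with nodes of the Coxeter diagram, and subsets of $S$ with the subdiagrams they induce. Distinct nodes $s,t$ are \emph{joined} if $A_{st}\ne0$. We write $T+y$ and $T-y$ for adding and removing a node, and $A_T$ for the principal submatrix on $T$. A spherical set $T$ defines a face $P_T$ of codimension $|T|$. In particular, the vertices of $P$ are identified with the spherical sets of $d$ nodes.

\subsection{Dual complexes}
The \emph{dual sphere} of a simple polytope is the simplicial complex whose simplices are the sets of facets with a common point. Let $V$ be a vertex, regarded as a set of facets. For $i\in V$, the edge at $V$ that leaves the facet $i$ ends at a vertex $V-i+w_i$. Two edges at $V$ are in the same \emph{class} if they have the same $w_i$.

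\begin{lemma}\label{lem:class}
A set of edges at a vertex of a simple polytope spans a simplex if and only if it lies in one class. If two facets of a simple polytope of dimension at least three are simplices and intersect, then the polytope is a simplex.
\end{lemma}

\begin{proof}
The edges at a vertex of a simplex all end on the opposite facet. Conversely, if $w_i=w$ for all $i\in X\subset V$, then the dual sphere of the face spanned by these edges contains the boundary of the simplex $X+w$. The two spheres have the same dimension, so they coincide. For the second statement, look at a common vertex of the two facets. The edges of each facet lie in one class, the two facets share an edge, and together they contain all edges at that vertex.
\end{proof}

\subsection{Spherical diagrams}
The classification of finite Coxeter groups gives the following facts.
\begin{enumerate}[label=\textup{(S\arabic*)}]
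\item A connected spherical diagram is a path, or a path with one extra leaf attached. Hence a connected subset of a spherical set $T$ is joined to at most three other nodes of $T$. A connected spherical diagram with at least nine nodes has type $A_n$, $B_n$ or $D_n$.
\item A path with seven nodes, together with a further node joined to its middle node, is never spherical.
\end{enumerate}
Let $T$ be spherical. As its diagram is a forest, $A_T$ is conjugate by a positive diagonal matrix to a symmetric matrix, which is positive definite. Writing $A_T=2\,\mathrm{Id}-B$ with $B\ge0$, we get $A_T^{-1}=\frac12\sum_{n\ge0}(B/2)^n$. So the entries of $A_T^{-1}$ are nonnegative, increase with $T$, and are positive exactly for pairs of nodes in the same component. For $y,y'\notin T$ put
\[
 g_T(y,y')=A_{yT}\,A_T^{-1}A_{Ty'}\ge0 .
\]
This quantity increases with $T$. It is the sum of $g_Y(y,y')$ over the components $Y$ of $T$ that are joined to both $y$ and $y'$. Taking a Schur complement gives
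\begin{equation}\label{eq:rank}
 \operatorname{rank}\bigl(A_{yy'}-g_T(y,y')\bigr)_{y,y'\in S\setminus T}\le d+1-|T| .
\end{equation}

\begin{lemma}\label{lem:minimal}
\begin{enumerate}
\item Let $M\subset S$ be a minimal nonspherical set. Then $\det A_M<0$, and either $|M|\le5$ or $M$ is a cycle with all labels $3$.
\item If $T$ is spherical and $T+y$ is not, then $\det A_{T+y}/\det A_T=2-g_T(y,y)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A minimal nonspherical diagram is connected, and is either affine or a Lann\'er diagram, the latter having at most five nodes~\cite[Section~6.9]{Dav08}. In both cases it is a tree or a cycle. If $|M|=2$, then $\det A_M\le0$ by~(F1). Otherwise all labels are finite. Let $A^0$ be the symmetric matrix with entries $-2\cos(\pi/m_{st})$, $s,t\in M$. Then $\det A^0\le0$, with equality in the affine case. For a tree we have $\det A_M=\det A^0$. For a cycle,
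\[
 \det A_M=\det A^0-(\lambda+\lambda^{-1}-2)\prod2\cos(\pi/m_{st})
\]
for some $\lambda>0$, the product being taken over the edges of the cycle. Thus $\det A_M\le0$, with equality for affine trees. The affine diagrams that are not trees are the cycles with all labels $3$, so it remains to exclude $\det A_M=0$.

Suppose that $\det A_M=0$ and fix $s\in M$. The vector $c$ with $c_s=1$ and $c_{M-s}=-A_{M-s}^{-1}A_{M-s,s}$ has positive entries and satisfies $A_Mc=0$. Put $u=\sum_{t\in M}c_tb_t$. Then $\alpha_t(u)=0$ for $t\in M$ and $\alpha_t(u)\le0$ for $t\notin M$. By~(F2) the facets in $M$ have no common point, so $u=0$. Hence no node outside $M$ is joined to $M$. So $M=S$ and $Ac=0$, contrary to~(F3).

(ii) Choose a minimal nonspherical $M\subset T+y$. It contains $y$, and
\[
 2-g_T(y,y)\le2-g_{M-y}(y,y)=\det A_M/\det A_{M-y}<0 .\qedhere
\]
\end{proof}

Let $V$ be a vertex of $P$ and $y\notin V$. We say that $y$ \emph{closes} a component $Y$ of the diagram $V$ if $Y+y$ is a cycle with all labels $3$ and $y$ is joined to no node of $V\setminus Y$.

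\begin{lemma}\label{lem:dichotomy}
Either $y$ closes a component of $V$, or $V+y$ contains a minimal nonspherical set $N$ with $|N|\le8$. In the second case every node of $N-y$ is at distance at most three, in the diagram $V$, from a node joined to $y$.
\end{lemma}

\begin{proof}
The set $V+y$ has $d+1$ nodes, so it contains a minimal nonspherical set $M$, and $y\in M$. Suppose that $|M|>8$, so that $M$ is a cycle. If no node of $V\setminus M$ is joined to $M$, then $y$ closes $M-y$. If $t\in V\setminus M$ is joined to $z\in M$, then by~(S2) the node $t$ and the seven-node arc of $M$ centred at $z$ form a nonspherical set of eight nodes, which contains the required $N$. Finally, $N$ is a cycle with at most eight nodes or is connected with at most five nodes. In either case each of its nodes is within distance four of $y$ in $N$.
\end{proof}

\section{Facets attached at two places}\label{sec:two}

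In this section and the next, $F=P_T$ is a face of dimension $k$ that is not a simplex, and $V\supset T$ is one of its vertices. Distances are measured in the diagram $V$, and nodes in different components are at infinite distance.

Choose a longest path in each component of $V$ and sort its nodes by their position modulo $7$. By~(S1) at most one node of each component is left over, and these nodes form an eighth group. Hence there is a set
\[
 X\subset V\setminus T,\qquad |X|\ge k/8,
\]
whose elements are at mutual distance at least seven. Every node of $V$ is within distance three of at most one element of $X$.

\begin{definition}
A node $y\in S\setminus V$ is \emph{near} $i\in X$ if it is joined to a node of $V$ at distance at most three from $i$.
\end{definition}

\begin{proposition}\label{prop:two}
Let $J\subset X$ have $1200$ elements. Then there are a subset $I\subset J$, a spherical set $R\supset T$ with $|V\setminus(R\cup I)|\le1$, and a node $y\notin R\cup V$ such that $R+y$ is spherical, the face $P_{R+y}$ is not a simplex, and $y$ is near two elements of $I$.
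\end{proposition}

The proof occupies the rest of this section.

\subsection{The face $G$}
Since $39\cdot29<1200$, the set $J$ meets forty components of $V$ or has thirty elements in one component $Y$. In the latter case these thirty elements lie on the chosen path of $Y$, and we drop the first and the last of them. The remaining ones are at distance at least seven from both ends of the path. So we can choose $I\subset J$ and $R$ according to one of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $I$ consists of $40$ nodes in distinct components of $V$. Put $R=V\setminus I$.
\item $I$ consists of the $28$ remaining nodes in $Y$, and no node closes $Y$. Put $R=V\setminus I$.
\item $I$ consists of the $28$ remaining nodes in $Y$, and a node $w$ closes $Y$. Then $V-i+w$ is a vertex for every $i\in Y$. Since $F$ is not a simplex, Lemma~\ref{lem:class} provides a node $t\in V\setminus(T\cup Y)$. Put $R=(V\setminus I)-t+w$.
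\end{enumerate}
In all cases $R$ is spherical and contains $T$, and $G=P_R$ has dimension $r=|I|$. The elements of $I$ give facets of $G$. In cases~(a) and~(b) they meet at a vertex. In case~(c) they have no common point, but any $r-1$ of them meet on the facet $t$, which is therefore a simplex. The other facets of $G$ are given by the nodes $y\notin R\cup V$ with $R+y$ spherical. We call these \emph{new}, and we call $y$ \emph{large} if moreover $P_{R+y}$ is not a simplex.

Assume, for a contradiction, that
\begin{equation}\label{eq:assume}
 \text{no large facet of $G$ is near two elements of $I$.}
\end{equation}

\subsection{Colouring the new facets}

\begin{lemma}\label{lem:colour}
Each new facet $y$ can be given a colour $i\in I$ such that $R+i+y$ is not spherical. If $y$ is large, the colour can be chosen so that $y$ is near $i$, or else we are in case~\textup{(a)} and $y$ closes the component of $i$.
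\end{lemma}

\begin{proof}
Consider cases~(a) and~(b). Every nonspherical subset of $V+y$ meets $I$, because $R+y$ is spherical.

Let $y$ be large. If $V+y$ contains a set $N$ as in Lemma~\ref{lem:dichotomy}, then $y$ is near every element of $N\cap I$. By~\eqref{eq:assume}, $N\cap I=\{i\}$, and we use the colour $i$. Otherwise $y$ closes a component of $V$, which must meet $I$. This is impossible in case~(b). In case~(a) the component contains exactly one element of $I$, which we take as the colour.

Now let the facet $y$ of $G$ be a simplex. It meets exactly $r$ other facets of $G$. If no colour is available, these are the elements of $I$, and so $V-i+y$ is spherical for every $i\in I$. Then every nonspherical subset of $V+y$ contains $I$. As $r>8$, Lemma~\ref{lem:dichotomy} shows that $y$ closes a component containing $I$, which is excluded in both cases.

In case~(c), let $M=Y+w$. Every new facet $y$ is joined to $M$. Otherwise the principal submatrix of $A$ on the $d+2$ nodes $V+w+y$ would be the direct sum of $A_M$ and $A_{(V\setminus Y)+y}$. Both summands are invertible by Lemma~\ref{lem:minimal}, whereas $A$ has rank at most $d+1$. So let $y$ be joined to $z\in M$. By~(S2), the node $y$ and the seven-node arc of $M$ centred at $z$ form a nonspherical set. Since $M\setminus I\subset R$, this arc meets $I$, necessarily in a single node $i$. Then $R+i+y$ is not spherical and $y$ is near $i$.
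\end{proof}

The next step is the usual degree argument for Sperner's lemma.

\begin{lemma}\label{lem:sperner}
There is a vertex $V'=R\cup\{y_i:i\in I\}$ of $G$ in which $y_i$ is a new facet of colour $i$. All but at most one of the $y_i$ are large.
\end{lemma}

\begin{proof}
We work with chains modulo $2$ in the dual sphere of $G$. In cases~(a) and~(b), let $D$ be the sum of all $(r-1)$-simplices other than $I$. In case~(c), let $D$ be the sum of all $(r-1)$-simplices not containing $t$. In each case $\partial D=\partial I$, and $I$ does not occur in $D$.

Send $i\in I$ to the vertex $e_i$ of the cross-polytope in $\RR^I$, and send every new facet of colour $i$ to $-e_i$. By Lemma~\ref{lem:colour}, no simplex of $D+I$ is sent to a set containing two opposite vertices. So $D+I$ is mapped to an $(r-1)$-cycle in the boundary of the cross-polytope. The simplex $\{e_i:i\in I\}$ has only the preimage $I$, so this cycle is the fundamental class. Hence some simplex of $D$ is mapped onto $\{-e_i:i\in I\}$, and it gives $V'$.

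Thus $G$ has at least $2r$ facets and is not a simplex. By Lemma~\ref{lem:class}, at most one of its facets through $V'$ is a simplex.
\end{proof}

From now on we keep only the large $y_i$. By~\eqref{eq:assume} and Lemma~\ref{lem:colour}, such a node $y_i$ is not near any $j\in I-i$. In particular it is not joined to $j$.

\subsection{Case (a)}
At least $39$ nodes $y_i$ remain. Say that two of them \emph{conflict} if they are joined to each other or to a common component of $V$.

A component of $V$ is joined to at most ten of the $y_i$. Indeed, if it misses $I$, then it is a connected subset of $V'$, and~(S1) gives the bound three. If it contains $j\in I$, then removing $j$ leaves at most three connected subsets of $V'$, each joined to at most three of the $y_i$, and only $y_j$ can be joined to $j$. Moreover, $y_i$ is joined to at most three nodes of $V'$ and to at most one node of $I$. Hence $y_i$ conflicts with at most $4\cdot9=36$ of the others.

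So there are two nodes $y\ne y'$ among the $y_i$ that do not conflict. For them
\[
 A_{yy'}=A_{y'y}=g_V(y,y')=g_V(y',y)=0 .
\]
By Lemma~\ref{lem:minimal}(ii), both $2-g_V(y,y)$ and $2-g_V(y',y')$ are nonzero. The matrix in~\eqref{eq:rank} for the spherical set $V$ therefore has rank at least two. Since $|V|=d$, this is a contradiction.

\subsection{Cases (b) and (c)}
At least $27$ nodes $y_i$ remain, and each $y_i$ is near $i$. The component $Y$ has type $A_n$, $B_n$ or $D_n$. Let $Y^\circ$ be its chosen path without the first three and the last three nodes. All labels in $Y^\circ$ are $3$, and the nodes within distance three of $I$ lie in $Y^\circ$.

The set $Y\setminus Y^\circ$ consists of two connected subsets of $V'$, so at most six of the $y_i$ are joined to it. Discard them. If a remaining $y_i$ is joined to $z\in Y^\circ$, then the seven-node path centred at $z$ meets $I$, by~(S2) and because $R+y_i$ is spherical. So $z$ is within distance three of an element of $I$, which must be $i$. We are left with at least $21$ nodes $y_i$, each joined to $Y$ precisely in a nonempty subset of the interval of radius three around $i$. These intervals are pairwise disjoint.

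Put $U=V$ in case~(b) and $U=V-t$ in case~(c). Then $Y$ is a component of $U$, and $U\setminus Y\subset V'$. Now say that two of the $y_i$ conflict if they are joined to each other or to a common component of $U\setminus Y$. The union of $y_i$ with the components of $U\setminus Y$ joined to it is a connected subset of $V'$. By~(S1), the node $y_i$ conflicts with at most three others. Hence we can choose six of them without conflicts. Call them
\[
 x_1,\ x_1',\ x_2,\ x_2',\ x_3,\ x_3',
\]
in the order of their intervals along $Y^\circ$. Then
\begin{equation}\label{eq:block}
 A_{x_ax_b'}-g_U(x_a,x_b')=-g_Y(x_a,x_b')\qquad(1\le a,b\le3).
\end{equation}
The following lemma is an instance of the theory of Green's matrices~\cite{GK02}.

\begin{lemma}\label{lem:green}
The matrix $\bigl(g_Y(x_a,x_b')\bigr)_{1\le a,b\le3}$ is invertible.
\end{lemma}

\begin{proof}
After rescaling we may assume that $A_Y$ is symmetric. Order $Y^\circ$ from left to right. For $z\le z'$ in $Y^\circ$, the cofactor formula gives $(A_Y^{-1})_{zz'}=u(z)v(z')$. Here $u(z)>0$ is the determinant of the part of $Y$ to the left of $z$, and $v(z')>0$ is the determinant of the part to the right of $z'$, divided by $\det A_Y$. The principal $2\times2$ minors of $A_Y^{-1}$ are positive, so $h=u/v$ is strictly increasing. For all $z,z'\in Y^\circ$,
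\[
 (A_Y^{-1})_{zz'}=v(z)v(z')\min\{h(z),h(z')\}.
\]
Let $p_a=\sum_{z\in Y^\circ}|A_{x_az}|v(z)>0$, and let $\xi_a$ be the mean of $h$ with the weights $|A_{x_az}|v(z)$. Define $q_b>0$ and $\eta_b$ in the same way from the weights $|A_{zx_b'}|v(z)$. Since the six intervals are disjoint, we have $0<\xi_1<\eta_1<\xi_2<\eta_2<\xi_3<\eta_3$ and
\[
 g_Y(x_a,x_b')=p_aq_b\min\{\xi_a,\eta_b\}.
\]
Finally,
\[
 \det\begin{pmatrix}\xi_1&\xi_1&\xi_1\\ \eta_1&\xi_2&\xi_2\\ \eta_1&\eta_2&\xi_3\end{pmatrix}
 =\xi_1(\xi_2-\eta_1)(\xi_3-\eta_2)>0 .\qedhere
\]
\end{proof}

By~\eqref{eq:block} and Lemma~\ref{lem:green}, the matrix in~\eqref{eq:rank} for the spherical set $U$ has rank at least three. But $|U|\ge d-1$, so its rank is at most two. Thus~\eqref{eq:assume} fails in every case, and Proposition~\ref{prop:two} is proved.\qed

\section{A count in the dual sphere}\label{sec:count}

Put $c=5\cdot10^6$, and write $f_0$ for the number of vertices of a polytope.

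\begin{proposition}\label{prop:count}
Let $F$ be a $k$-face of $P$ that is not a simplex, with $k\ge19200$. Then at least $k^2/c$ facets of $F$ are not simplices.
\end{proposition}

\begin{proof}
We keep $T$, $V$ and $X$ from Section~\ref{sec:two}. Let $\mathcal Y$ be the set of nodes $y\notin V$ such that $P_{T+y}$ is a facet of $F$ and is not a simplex. To each $y\in\mathcal Y$ we assign at most fifteen pairs of elements of $X$. If $y$ is joined to at least six nodes of $V$, we fix six of these nodes and assign to $y$ those pairs among them that lie in $X$. Otherwise $y$ is near at most five elements of $X$, and we assign to $y$ all pairs of these elements. Let $\mathcal G$ be the graph on $X$ whose edges are the assigned pairs.

We claim that every set $J\subset X$ with $1200$ elements contains an edge of $\mathcal G$. Take $I$, $R$ and $y$ from Proposition~\ref{prop:two}. The face $P_{R+y}$ of $P_{T+y}$ is not a simplex, so $y\in\mathcal Y$. If $y$ is joined to at most five nodes of $V$, then the two elements of $I$ near which it lies form an assigned pair. Otherwise, consider the six fixed nodes. At most three of them lie in $R$, because $R+y$ is spherical, and at most one lies outside $R\cup I$. So two of them lie in $I$, and the claim follows.

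Let $n=|X|$, so that $n\ge k/8\ge2400$. By Tur\'an's theorem, the number of edges of $\mathcal G$ is at least $n^2/2400-n/2\ge n^2/4800$. Hence
\[
 |\mathcal Y|\ge\frac{k^2}{15\cdot64\cdot4800}>\frac{k^2}{c}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:vertices}
If $F$ is a $k$-face of $P$ that is not a simplex and $k\ge c$, then $f_0(F)\ge k!/c^k$.
\end{corollary}

\begin{proof}
For $k=c$ the right-hand side is at most $1$. Let $k>c$. Each vertex of $F$ lies in exactly $k$ facets of $F$. By Proposition~\ref{prop:count} and induction,
\[
 k\,f_0(F)\ge\frac{k^2}{c}\cdot\frac{(k-1)!}{c^{k-1}} .\qedhere
\]
\end{proof}

\section{Faces with few vertices}\label{sec:small}

Nikulin's inequality~\cite{Nik81} provides faces with few vertices in any simple polytope of large dimension, but these faces may be simplices. We adapt its proof by a generic linear function~\cite{Kho86} so as to avoid simplices.

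\begin{proposition}\label{prop:small}
Let $Q$ be a simple $d$-polytope that is not a simplex, and let $3\le k\le d/16$. Then $Q$ has a $k$-face that is not a simplex and has at most $2k\cdot16^k$ vertices.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the set of $k$-faces that are not simplices. A \emph{corner} is a vertex together with $k$ edges at it which do not all lie in one class. By Lemma~\ref{lem:class}, the set $\mathcal F$ is nonempty and the number of corners is $\sum_{F\in\mathcal F}f_0(F)$. Fix a linear function taking distinct values at the vertices. A corner is \emph{extremal} if its edges all ascend or all descend from its vertex. Each $F\in\mathcal F$ has exactly two extremal corners. So it is enough to show that the number of corners is at most $k\cdot16^k$ times the number of extremal corners. We shall use that
\begin{equation}\label{eq:binom}
 \binom dk\le\Bigl(\frac{d}{m-k}\Bigr)^k\binom mk\le16^k\binom mk\qquad\text{for every integer }m\ge d/8 .
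\end{equation}
Let $\mathcal D$ be the set of faces of dimension greater than $d/4$ that are simplices and are maximal among such faces.

First let $V$ be a vertex lying in no member of $\mathcal D$. Each class at $V$ has at most $d/4$ edges. There are $m\ge d/2$ edges at $V$ that all ascend or all descend. A random $k$-subset of them lies in one class with probability at most $(d/4-1)/(m-1)\le1/2$. So there are at least $\frac12\binom mk$ extremal corners at $V$, out of at most $\binom dk$ corners. By~\eqref{eq:binom} the ratio is at most $2\cdot16^k$.

Now let $\Delta\in\mathcal D$ have dimension $n$, where $d/4<n<d$. At each vertex of $\Delta$, the edges of $\Delta$ form a full class. A corner at such a vertex contains an edge not in $\Delta$, so the number of corners at vertices of $\Delta$ is at most
\begin{equation}\label{eq:all}
 (n+1)(d-n)\binom{d-1}{k-1}\le(d-n)\,k\binom dk .
\end{equation}
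Let $t$ be one of the $d-n$ facets containing $\Delta$. At each vertex of $\Delta$ exactly one edge leaves $t$. Among these $n+1$ edges there are $m=\lceil(n+1)/2\rceil\ge d/8$ which all ascend or all descend from $\Delta$, say ascend. The initial vertices of any $k$ of them span a $(k-1)$-face $\Delta'$ of $\Delta$. At the lowest vertex of $\Delta'$, the edges of $\Delta'$ and the edge leaving $t$ form an extremal corner. In the descending case we use the highest vertex. This gives $(d-n)\binom mk$ extremal corners at vertices of $\Delta$. By~\eqref{eq:binom}, the quantity~\eqref{eq:all} is at most $k\cdot16^k$ times this number.

Each extremal corner constructed in the last paragraph has $k-1\ge2$ edges in one class and one edge outside it. It therefore determines $\Delta$, $t$ and $\Delta'$, and no extremal corner has been counted twice. Summing over $\mathcal D$ and over the vertices lying in no member of $\mathcal D$ completes the proof.
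\end{proof}

\section{The dimension bound}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=50c=2.5\cdot10^8$, so that $d\ge16k$. Suppose that $P$ is not a simplex. By Proposition~\ref{prop:small}, it has a $k$-face $F$ that is not a simplex and satisfies $f_0(F)\le2k\cdot16^k$. By Corollary~\ref{cor:vertices},
\[
 f_0(F)\ge\frac{k!}{c^k}\ge\Bigl(\frac{50}{e}\Bigr)^k>18^k>2k\cdot16^k ,
\]
a contradiction. So $P$ is a simplex. By~(F2), the set $S$ is then a minimal nonspherical set with $d+1>5$ nodes. By Lemma~\ref{lem:minimal}(i), its diagram is the cycle $\widetilde A_d$ and $\det A<0$. For a Coxeter simplex with such a Cartan matrix, the domain $\Omega$ is an open simplex~\cite{MV00,Mar17}.
\end{proof}

The corollary follows by an argument of Charney and Davis~\cite{CD00}, which recognizes reflections by their centralizers.

\begin{proof}[Proof of Corollary~\ref{cor:abstract}]
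Suppose that a subgroup $W$ of finite index in $\Gamma$ is a Coxeter group. It divides $\Omega$, so it is a virtual Poincar\'e duality group of dimension $d$. By~\cite[Theorem~10.9.2]{Dav08}, $W$ is the product of a finite group and a Coxeter group $W_0$ whose Davis complex $\Sigma$ is a homology $d$-manifold. The group $W_0$ also divides $\Omega$.

Let $s$ be a Coxeter generator of $W_0$, with centralizer $C$ in $W_0$. For any proper cocompact action of $W_0$, the group $C$ acts properly and cocompactly on the fixed set of $s$. In $\Sigma$ this set is a wall, which is a contractible homology $(d-1)$-manifold. So $C$ has virtual cohomological dimension $d-1$. In $\Omega$ the fixed set is the intersection of $\Omega$ with the $(+1)$-eigenspace of $s$, which is a nonempty open cell. This cell must therefore have dimension $d-1$, and $s$ is a reflection. Thus $W_0$ is generated by reflections, and $\Omega$ is a simplex by Theorem~\ref{thm:main}.
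\end{proof}

\subsection*{Questions}
Compact hyperbolic Coxeter polytopes exist in dimension $8$~\cite{Bug92}, and we expect the true bound in Theorem~\ref{thm:main} to be much closer to this value than to ours.

\begin{question}
What is the largest dimension of a compact projective Coxeter polytope that is not a simplex?
\end{question}

Our proof uses compactness in two ways: $P$ is simple, and the determinants in Lemma~\ref{lem:minimal} do not vanish. Both can fail in the presence of cusps.

\begin{question}
Does Theorem~\ref{thm:main} hold, with some constant, for reflection groups whose quotient has finite Hilbert volume?
\end{question}

\begin{thebibliography}{CLM20}

\bibitem[Ben04]{Ben04} Y.~Benoist, \emph{Convexes divisibles I}, Algebraic groups and arithmetic, Tata Inst. Fund. Res., Mumbai, 2004, 339--374.

\bibitem[Ben06]{Ben06} Y.~Benoist, \emph{Convexes divisibles IV: structure du bord en dimension 3}, Invent. Math. \textbf{164} (2006), 249--278.

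\bibitem[BV24]{BV24} P.-L.~Blayac and G.~Viaggi, \emph{Divisible convex sets with properly embedded cones}, Publ. Math. Inst. Hautes \'Etudes Sci. (2024).

\bibitem[Bug92]{Bug92} V.~O.~Bugaenko, \emph{Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices}, Adv. Soviet Math. \textbf{8} (1992), 33--55.

\bibitem[CD00]{CD00} R.~Charney and M.~W.~Davis, \emph{When is a Coxeter system determined by its Coxeter group?}, J. London Math. Soc. (2) \textbf{61} (2000), 441--461.

\bibitem[CLM20]{CLM20} S.~Choi, G.-S.~Lee and L.~Marquis, \emph{Convex projective generalized Dehn filling}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{53} (2020), 217--266.

\bibitem[Dav08]{Dav08} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[GK02]{GK02} F.~R.~Gantmacher and M.~G.~Krein, \emph{Oscillation matrices and kernels and small vibrations of mechanical systems}, AMS Chelsea, 2002.

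\bibitem[GZ26a]{GZ26a} L.~Guo and F.~Zheng, \emph{On the minimality of the compact right-angled $120$-cell}, arXiv:2610.33053.

\bibitem[GZ26b]{GZ26b} L.~Guo and F.~Zheng, \emph{Dimension bounds for finite-volume hyperbolic Coxeter polytopes}, arXiv:2611.01795.

\bibitem[J\'S03]{JS03} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. \textbf{78} (2003), 555--583.

\bibitem[KV67]{KV67} V.~G.~Kac and E.~B.~Vinberg, \emph{Quasi-homogeneous cones}, Mat. Zametki \textbf{1} (1967), 347--354.

\bibitem[Kho86]{Kho86} A.~G.~Khovanskii, \emph{Hyperplane sections of polyhedra, toroidal manifolds and discrete groups in Lobachevskii space}, Funct. Anal. Appl. \textbf{20} (1986), 41--50.

\bibitem[Kol26]{Kol26} A.~Kolpakov, \emph{Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes}, arXiv:2611.31913.

\bibitem[MV00]{MV00} G.~A.~Margulis and E.~B.~Vinberg, \emph{Some linear groups virtually having a free quotient}, J. Lie Theory \textbf{10} (2000), 171--180.

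\bibitem[Mar17]{Mar17} L.~Marquis, \emph{Coxeter group in Hilbert geometry}, Groups Geom. Dyn. \textbf{11} (2017), 819--877.

\bibitem[Nik81]{Nik81} V.~V.~Nikulin, \emph{On the classification of arithmetic groups generated by reflections in Lobachevsky spaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 113--142.

\bibitem[Pro86]{Pro86} M.~N.~Prokhorov, \emph{The absence of discrete reflection groups with noncompact fundamental polyhedron of finite volume in Lobachevskii space of large dimension}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{50} (1986), 413--424.

\bibitem[Vin71]{Vin71} E.~B.~Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR Izv. \textbf{5} (1971), 1083--1119.

\bibitem[Vin84]{Vin84} E.~B.~Vinberg, \emph{Absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension}, Tr. Mosk. Mat. Obs. \textbf{47} (1984), 68--102.

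\end{thebibliography}

\end{document}
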